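\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\def\ve{\varepsilon}
\def\vr{\varrho}
\def\mm{{\bf m}}
\def\tt{{\bf t}}
\def\A{{\cal A}}
\def\U{{\cal U}}
\def\Area{{\rm Area}}
\def\cq{\hfill$\square$\par\medskip}
\def\proof{\noindent{\bf Proof:}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\bf LARGE DEVIATIONS OF DISTANCES\\ IN LARGE PLANAR MAPS\\ AND IN THE BROWNIAN MAP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a large deviation principle for the metric of the Brownian map. For every compact metric space $X$, the Brownian map with distances multiplied by $\ve$ is close to $X$ with probability $\exp(-\A(X)^2/\ve^4)$, to leading exponential order. Here $\A(X)$ is the least limiting area of polyhedral Finsler spheres converging to $X$. For every $k$, we obtain a similar statement for the matrix of distances between $k$ random points. The rate is then the square of a filling area, and it is explicit up to a constant when $k=4$. These results apply to distances in large planar maps.
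\end{abstract}

\section{Introduction}

The purpose of this work is to determine how likely the Brownian map is to look like a prescribed metric space. The Brownian map is the scaling limit of large random planar maps \cite{LG13,M13}, and it is regarded as the two-dimensional counterpart of Brownian motion. If $B$ is Brownian motion on $[0,1]$, Schilder's theorem implies that $\ve B$ follows a given curve of length $L$ with probability roughly $\exp(-L^2/2\ve^2)$. We show that the Brownian map obeys the same law, with area in place of length and $\ve^4$ in place of $\ve^2$. Le Gall \cite{LG10} found that geodesics from the root of the Brownian map are organized as on a Riemannian sphere. Here classical geometry appears in another way, through the rate function.

Let us first state a consequence for discrete maps. Let $Q_n$ be a uniform rooted quadrangulation of the sphere with $n$ faces, and let $v_1,v_2,\ldots$ be independent uniform vertices. The law of the graph distances between $v_1,\ldots,v_k$ has an explicit form for $k\leq 3$ \cite{BDG,BG}, but no such formula is available for $k\geq4$.

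\begin{proposition}\label{discrete}
There is a constant $\kappa\in\,]0,\infty[$ with the following property. Let $d$ be a pseudo-metric on $\{1,2,3,4\}$, and let $\Sigma_1\geq\Sigma_2\geq\Sigma_3$ be the numbers $d_{12}+d_{34}$, $d_{13}+d_{24}$, $d_{14}+d_{23}$ in decreasing order. Then
$$\lim_{\delta\to0}\lim_{\ve\to0}\lim_{n\to\infty}\ve^4\log P\Big(\max_{i,j}|\ve n^{-1/4}d_{gr}(v_i,v_j)-d_{ij}|<\delta\Big)=-\kappa\,(\Sigma_1-\Sigma_2)^2(\Sigma_1-\Sigma_3)^2,$$
where each of the two inner limits may be read as $\liminf$ or as $\limsup$.
\end{proposition}

The general statement requires a notion of area. An {\it area function} is a nonnegative function $J$ on the set of seminorms on $\R^2$ such that
\begin{itemize}
\item $J(N\circ A)=|\det A|\,J(N)$ for every invertible linear map $A$;
\item $J(N)\leq J(N')$ if $N\leq N'$;
\item $c/|B_N|\leq J(N)\leq C/|B_N|$ for two positive constants $c,C$, where $|B_N|$ is the Lebesgue measure of the unit ball of $N$.
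\end{itemize}
The Hausdorff and Holmes--Thompson areas are examples. A {\it normed sphere} $S$ is a two-sphere obtained by gluing isometrically, along their edges, finitely many triangles $\Delta$, each lying in a normed plane $(\R^2,N_\Delta)$. We equip $S$ with its path metric $d_S$ and set $\Area(S)=\sum_\Delta J(N_\Delta)\,|\Delta|$.

A {\it target} $Y$ is either a compact metric space $X$ or a pseudo-metric $d$ on $\{1,\ldots,k\}$. In the first case, $\U_\delta(Y)$ denotes the open Gromov--Hausdorff ball of radius $\delta$ centered at $X$. In the second case, it denotes the set of compact metric spaces containing $k$ points whose mutual distances differ from the $d_{ij}$ by less than $\delta$. We put
$$\A(Y)=\lim_{\delta\downarrow0}\ \inf\{\Area(S): S\hbox{ normed sphere},\ S\in\U_\delta(Y)\}\in[0,\infty].$$
Thus $\A(X)$ is defined in the manner of Lebesgue's area of a surface, and $\A(d)$ is a filling area in the spirit of Gromov \cite{Gr}.

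Let $(\mm,D)$ be the Brownian map with volume measure $\lambda$, normalized as the limit of $n^{-1/4}Q_n$. We write $\ve\mm$ for the space $(\mm,\ve D)$.

\begin{theorem}\label{main1}
There exists an area function $J$ such that, for every compact metric space $X$,
$$\lim_{\delta\to0}\liminf_{\ve\to0}\ve^4\log P(d_{GH}(\ve\mm,X)<\delta)=\lim_{\delta\to0}\limsup_{\ve\to0}\ve^4\log P(d_{GH}(\ve\mm,X)<\delta)=-\A(X)^2.$$
\end{theorem}

\begin{theorem}\label{main2}
Let $x_1,\ldots,x_k$ be sampled independently from $\lambda$. With the same $J$, for every pseudo-metric $d$ on $\{1,\ldots,k\}$,
$$\lim_{\delta\to0}\lim_{\ve\to0}\ve^4\log P\Big(\max_{i,j}|\ve D(x_i,x_j)-d_{ij}|<\delta\Big)=-\A(d)^2,$$
where the inner limit may be read as $\liminf$ or as $\limsup$.
\end{theorem}

\begin{proposition}\label{rate}
{\rm(i)} $\A(S)=\Area(S)$ for every normed sphere $S$.

{\rm(ii)} For $k=4$, $\A(d)=\frac12J(\ell^1)(\Sigma_1-\Sigma_2)(\Sigma_1-\Sigma_3)$.

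{\rm(iii)} $\A(X)=0$ if and only if $X$ is a real tree, and $\A(d)=0$ if and only if $d$ is a tree metric. Moreover $\A(d)<\infty$ if and only if $d$ is a limit of distance matrices of $k$ vertices in planar graphs with edge lengths.
\end{proposition}

\noindent{\bf Remarks.} (i) By \cite[Theorem 4.1.11]{DZ}, both theorems give a weak large deviation principle with speed $\ve^{-4}$ and rate $\A^2$: the lower bound holds for open sets and the upper bound for compact sets. The rate function vanishes on all trees, so its level sets are not compact.

(ii) No regularity is assumed on $X$. It may be a fractal sphere, or infinitely many spheres joined by trees.

(iii) The function $J$ is defined in Section 5 as a free energy. We do not know a closed formula for it.

\smallskip
Let us comment on related work. The support theorem of Contreras Hip and Gwynne \cite{CG} shows that the Brownian map approximates any length metric on the sphere with positive probability, and we use this result as an input. We know of no published large deviation principle for the metric of the Brownian map. Such principles are known for the directed landscape \cite{DDV} and for first-passage percolation \cite{Ve}. The idea of locating a scale where an atypical metric is nearly a norm, and then tiling with copies of that scale, is due to Basu, Ganguly and Sly \cite{BGS}. Two difficulties are specific to our setting. There is no ambient lattice, so coordinates have to be produced. We obtain them by conformal parametrization, as in the Plateau problem in metric spaces \cite{LW,GW}. Also, the cuts must carry no entropy in the scaling limit. For this we cut along the simple geodesics of \cite{LG10}, using Miermont's bijection \cite{M09}. Cutting at minimal labels comes from Bouttier and Guitter \cite{BG}, and pieces with geodesic sides are used by Bettinelli and Miermont \cite{BM}.

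The paper is organized as follows. Sections 2 and 3 contain the basic objects and some preliminary estimates. Section 4 studies two operations on labelled maps, cutting and gluing. Section 5 defines $J$ and proves the lower bound. Section 6 gives the main estimate, which finds flat regions in an arbitrary sequence of quadrangulations approaching the target. The main results are proved in Section 7, and Section 8 returns to discrete maps.

\section{Quadrangulations and the Brownian map}

\subsection{The Brownian map}

The convergence of $n^{-1/4}Q_n$ to $\mm$ holds in the Gromov--Hausdorff--Prokhorov sense \cite{LG13,M13}, \cite[Theorem 7]{LG19}. We use the following facts.
\begin{description}
\item{(B1)} $\mm$ is a geodesic space homeomorphic to the sphere \cite{LGP}. It is the image of $[0,1]$ under a map sending Lebesgue measure to $\lambda$, and $D(s,t)\leq C(\widehat W_s+\widehat W_t-2\min_{[s,t]}\widehat W)$, where $\widehat W$ is the tip of the Brownian snake. In particular $D(s,t)\leq\Xi\,|s-t|^{1/5}$, where $\Xi$ has moments of all orders.
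\item{(B2)} $P({\rm diam}\,Q_n>yn^{1/4})\leq Ce^{-cy}$ \cite[Proposition 4]{CS}.
\item{(B3)} If $X$ is a length space homeomorphic to the sphere, then $P(d_{GH}(\mm,X)<\delta)>0$ for every $\delta>0$ \cite[Section 1.4]{CG}.
\end{description}

If $q$ is an unrooted quadrangulation with $|q|$ faces, $q/R$ denotes its vertex set with distances divided by $R$ and mass $R^{-4}$ on each vertex. For $\mu\geq1$, put
$$Z_R(\mu,{\cal Q})=R^{10}\sum_{q\in{\cal Q}}\frac{12^{-|q|}e^{-\mu|q|/R^4}}{|{\rm Aut}\,q|},\qquad
\Theta(\mu,\U)=c_0\int_0^\infty \frac{dV}{V^{7/2}}\,e^{-\mu V}P(V^{1/4}\mm\in\U),$$
where $V^{1/4}\mm$ carries the measure $V\lambda$. We write $Z_R(\mu,\U)$ when ${\cal Q}=\{q:q/R\in\U\}$. {\it We only consider sets $\U$ on which the diameter is bounded below by a positive constant.} The number of rooted quadrangulations with $n$ faces is asymptotic to a constant times $12^nn^{-5/2}$. Hence, for a suitable $c_0$,
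\begin{equation}\label{port}
\liminf_{R\to\infty}Z_R(\mu,\U)\geq\Theta(\mu,\U)\ \hbox{ if $\U$ is open},\qquad
\limsup_{R\to\infty}Z_R(\mu,\U)\leq\Theta(\mu,\U)\ \hbox{ if $\U$ is closed}.
\end{equation}
Here (B2) controls the contribution of small volumes.

\subsection{Miermont's bijection}

A {\it labelled map} is a planar map with $k\geq3$ numbered faces $f_1,\ldots,f_k$ and integer vertex labels $\ell$ that differ by at most $1$ along edges. Add in $f_i$ a vertex $s_i$, the {\it source}, with label $\tau_i=\min_{f_i}\ell-1$, the {\it delay}. Join each corner of $f_i$ to its {\it successor}, which is the next corner of $f_i$ with label smaller by one, or $s_i$ if there is none. Then erase the original edges.

By \cite[Theorem 4]{M09}, this is a bijection between labelled maps with $n$ edges and triples $(q,s,\tau)$, where $q$ is a quadrangulation with $n$ faces and, for $i\neq j$, $|\tau_i-\tau_j|<d_q(s_i,s_j)$ and $\tau_i-\tau_j+d_q(s_i,s_j)$ is even. Moreover $\ell(v)=\min_i(d_q(v,s_i)+\tau_i)$, and the minimum is attained at $i$ whenever $v$ is incident to $f_i$. Iterated successors form a geodesic to $s_i$.

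The {\it core} of a labelled map is obtained by repeatedly removing leaves, and its {\it scheme} by then suppressing vertices of degree two. A scheme has at most $2k-4$ vertices and $3k-6$ edges. The labelled map is recovered by grafting a labelled tree in each corner of the core.

Give each edge the weight $1/12$. Labelled trees with a given root label then have total weight $2$. Under the normalized measure, a tree has more than $y$ edges with probability $O(y^{-1/2})$, and it has a label differing from that of the root by more than $y$ with probability $O(y^{-2})$ \cite{BDG}. Since $3\cdot\frac1{12}\cdot2^2=1$, a core path of length $j$ with its trees is weighted as a random walk with uniform steps in $\{-1,0,1\}$ carrying independent trees.

An extra weight $e^{-\mu/R^4}$ per edge, with $\mu\geq1$, multiplies this by at most $(1-cR^{-2})^j$. Summing over $j$, the usual Green function bounds give the following.
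\begin{description}
\item{(W)} A core path with prescribed end labels has total weight at most $CR$. This weight is at most $C$ if the labels at its inner vertices must be at least the label at one specified end.
\end{description}

\subsection{Pieces}

A {\it piece} is a labelled plane tree $\tt$ with $p\geq2$ half-edges attached, called {\it stubs} and numbered in contour order. We write $|\tt|$ for its number of edges. The stubs split the corners into $p$ {\it sides}, side $j$ running from stub $j$ to stub $j+1$.

We associate a graph $G(\tt)$ with $\tt$. After the last corner of each side, append extra vertices whose labels decrease by one at each step, until the label is one less than the minimum on that side. The last extra vertex is the {\it apex} of the side. Then join each element of the extended side, other than the apex, to the first later element with label smaller by one. The descending paths from the first and the last corner of a side to its apex are its first and second {\it boundary paths}.

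Suppose that $\tt$ is part of a labelled map, its stubs being halves of core edges. A {\it seam} is the geodesic formed by the successors of the first or last corner of a side. Send each extra vertex to the vertex with the same label on the seam issued from the last corner of its side. This gives a graph morphism $\pi:G(\tt)\to q$, which maps boundary paths to initial parts of seams.

\begin{lemma}\label{lift}
Suppose that a labelled map is cut into pieces at the midpoints of some core edges. A corner visited by a seam lies on a boundary path of its own piece. A path of $q$ whose inner vertices avoid all seams lifts to one of the graphs $G(\tt)$.
\end{lemma}

\proof After its starting corner, a seam only visits strict running minima of the labels along the contour. Such a corner has a smaller label than all earlier corners of its side, so it lies on the first boundary path.

Each edge of $q$ starts from a corner. If the successor of this corner is not later in the same side, it lies on the seam issued from the last corner. So each edge of $q$ is the image of an edge of some $G(\tt)$. A vertex outside the seams has a single preimage, and the second assertion follows. \cq

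\section{Preliminary results}

Let ${\cal N}(t)$ be the least number of balls of radius $t$ needed to cover a space. Given $\zeta,\theta>0$, call a space {\it tame} if its diameter is at most $\sqrt\mu$ and all its balls of radius $\zeta$ have volume at least $e^{-\theta\sqrt\mu}$.

\begin{lemma}\label{tame}
Restrict attention to spaces of diameter at least $d_0\geq\zeta$.

{\rm(i)} $\Theta(\mu,\{{\cal N}(\mu^{-1/4})\geq j\})\leq C\mu^{1/4}e^{-cj}$ for all $j,\mu\geq1$.

{\rm(ii)} $\mu^{-1/2}\log\Theta(\mu,\{\hbox{not tame}\})\to-\infty$ as $\mu\to\infty$.
\end{lemma}

By (\ref{port}), the same bounds hold for $\limsup_RZ_R$, after doubling the radii.

\medskip
\proof (i) We work under the excursion measure ${\mathbb N}_0$ of the Brownian snake $W$, with duration $\sigma$ \cite{LG99}. Fix $h>0$ and put $T_0=0$. Let $T_{i+1}$ be the first time $u>T_i$ at which the part of $W_u$ above the minimal lifetime over $[T_i,u]$ has oscillation $h$. We have ${\mathbb N}_0(T_1<\infty)\leq Ch^{-2}$. By the strong Markov property, that part of the path evolves until time $\sigma$ as a snake started from the trivial path. So the later increments $T_{i+1}-T_i$ are independent copies of $h^4\xi$, for a fixed random variable $\xi>0$, as long as the excursion lasts. Therefore
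$${\mathbb N}_0(e^{-\mu\sigma};T_j<\sigma)\leq Ch^{-2}E[e^{-\mu h^4\xi}]^{j-1}.$$
Do the same in reversed time. If no time of either family separates $u$ from $u'$, both $\widehat W_u$ and $\widehat W_{u'}$ are within $h$ of the label of their common ancestor. By (B1), each interval of the resulting partition has an image of diameter at most $Ch$.

Taking $h$ equal to a small multiple of $\mu^{-1/4}$ gives the bound $C\mu^{1/2}e^{-cj}$ under ${\mathbb N}_0$, for which the volume has density proportional to $V^{-3/2}$. The Cauchy--Schwarz inequality and (B2) let us pass to the density $V^{-7/2}$.

(ii) By (B2), diameters larger than $\sqrt\mu$ contribute at most $C\exp(-c\mu^{3/5})$. By (B1), a ball of radius $\zeta$ in $V^{1/4}\mm$ has volume at least $cV^{-1/4}\Xi^{-5}$. This is smaller than $x$ with probability at most $C_p(xV^{1/4})^p$, for every $p$. \cq

\begin{lemma}\label{rect}
Let $x_1,\ldots,x_4$ be points of a geodesic space homeomorphic to the sphere. There is a $1$-Lipschitz map $\Psi$ from this space to $(\R^2,\ell^1)$ whose image contains a rectangle with sides $\frac12(\Sigma_1-\Sigma_2)$ and $\frac12(\Sigma_1-\Sigma_3)$.
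\end{lemma}

\proof Assume that $\Sigma_1=d_{13}+d_{24}$. Put $\alpha=d(x_1,\cdot)$, $\beta=d(x_2,\cdot)$ and $\Psi=\frac12(\alpha-\beta,\alpha+\beta)$. On geodesics $x_1x_2$, $x_2x_3$, $x_3x_4$, $x_4x_1$ we have respectively
$$\alpha+\beta=d_{12},\quad\alpha-\beta\geq d_{13}-d_{23},\quad\alpha+\beta\geq\Sigma_1-d_{34},\quad\alpha-\beta\leq d_{14}-d_{24}.$$
The image of this contractible loop thus winds around every inner point of the rectangle. \cq

\begin{lemma}\label{tiling}
Suppose that every vertex of $q$ is within distance $t\geq1$ of a set $F$ of at least three vertices. Then $q$ has a connected subgraph containing $F$ whose faces have perimeter at most $12t$. This subgraph is the union of at most $3|F|$ paths, each made of two geodesics of length at most $t$, issued from $F$ and joined by an edge.
\end{lemma}

\proof Contract the trees of a shortest-path forest rooted at $F$. All faces now have degree at most $4$. As long as some face has degree $1$ or $2$, delete one of its edges; this does not increase the degree of the adjacent face. At most $3|F|$ edges remain. Restore the forest paths from their endpoints to $F$. Each face is then bounded by at most four remaining edges and four forest paths of length at most $2t$. \cq

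\section{Two operations on labelled maps}

\subsection{Good pieces}

A basis $(e_1,e_2)$ is {\it adapted} to a norm $N$ if it consists of extreme points of the unit ball and maximizes $|\det|$ among pairs of unit vectors. Such bases exist, and they satisfy $\max(|a|,|b|)\leq N(ae_1+be_2)\leq|a|+|b|$.

A {\it template} is a pseudo-metric $\vr$ on the circle $\R/2p\Z$, $p\geq3$, of one of two kinds. A {\it cup} is the arc distance. A {\it parallelogram} has $p=4m$ and $\vr(y,y')=N(\varphi(y)-\varphi(y'))$, where $\varphi$ runs at unit speed around the parallelogram spanned by $2me_1$ and $2me_2$, for an adapted basis. We then put $|\vr|=4m^2|\det(e_1,e_2)|$. The reversed template is denoted by $\vr^*$. Both kinds satisfy
\begin{equation}\label{temp}
\vr(y,2j)\geq2\ \hbox{ if }y\notin\,]2j-2,2j+2[,\qquad\vr(2j-s,2j+s)\geq s\ \hbox{ if }0\leq s\leq1.
\end{equation}

Let $\tt$ be a piece with $p$ stubs and let $r>0$. A vertex with label $\ell$ on the first, respectively second, boundary path of side $j$ is given the {\it position} $2j-s$, respectively $2j+s$, where $s=\min(1,\ell^+/r)$. A vertex may have several positions. The {\it leg} of a stub is the path from its vertex to the nearest branching point of the subtree spanned by the stubs.

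For $\eta\leq1/10$, we say that $\tt$ is {\it $(\vr,\eta,r)$-good} if
\begin{itemize}
\item the vertex carrying each stub has a label within $\eta r$ of $r$, and this label is strictly smaller than the other labels on its leg;
\item each apex has a label within $\eta r$ of $0$;
\item $d_{G(\tt)}(u,u')\geq r(\vr(y,y')-\eta)$ whenever $u,u'$ have positions $y,y'$.
\end{itemize}
So a good piece is a filling of the template with no shortcuts. Set
$$w_r(\vr,\eta,\mu)=r^{5-2p}\max\sum12^{-|\tt|}e^{-\mu|\tt|/r^4}.$$
The sum is over good pieces with prescribed stub labels and with all labels at most $\mu r$, and the maximum is over the stub labels. There are at most $p-2$ branching points and $p-3$ paths between them, so (W) gives $w_r\leq C_p\mu^p$. We define
$$c(\vr,\eta)=\liminf_{\mu\to\infty}\liminf_{r\to\infty}\frac{-\log w_r(\vr,\eta,\mu)}{2\sqrt\mu}\geq0,\qquad c(\vr)=\sup_\eta c(\vr,\eta).$$
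The quantities $\bar c(\vr,\eta)$ and $\bar c(\vr)$ are defined in the same way with $\limsup$ in both places.

\subsection{Cutting}

Let $\zeta\leq\eta/100$. A {\it $(\vr,\eta,\zeta)$-ring} in a compact metric space is a family $(z_j)_{j\in\Z/p\Z}$ with the following two properties. First, $|d(z_j,z_{j+1})-2|<\zeta$. Second, if we put, for $y=2j+s$ and $0\leq s\leq2$,
$$X_y=\{v:d(v,z_j)\leq s+10\zeta,\ d(v,z_{j+1})\leq2-s+10\zeta\},$$
then $d(v,v')>\vr(y,y')-\eta$ whenever $v\in X_y$ and $v'\in X_{y'}$. A ring {\it at scale $a$} is a ring for the metric $d/a$.

A {\it system of type} $(\vr_i,\eta_i,\zeta_i,a_i)_{i\in I}$ is a finite family of such rings which are separated as follows. For each $i$, the points of all the other rings can be joined to one another by chains with steps smaller than $a_i$, which stay at distance greater than $10a_i$ from ring $i$. Containing a system of a given type is an open condition for $d_{GH}$. The {\it value} of the type is
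$$\sum_ia_i^2\min\big(c(\vr_i,\eta_i),c(\vr_i^*,\eta_i)\big).$$

\begin{proposition}\label{cut}
Fix a type with $k$ points in total, and put $\zeta=\min a_i\zeta_i$. Let ${\cal Q}$ be a set of quadrangulations such that $q/R$ contains a system of this type, has diameter at most $\frac12\mu\min a_i^5$, and gives volume at least $x$ to each ball of radius $\zeta$. For $R$ large,
$$Z_R(\mu,{\cal Q})\leq C\mu^Cx^{-k}\prod_i\max_{\vr\in\{\vr_i,\vr_i^*\}}w_{a_iR}(\vr,\eta_i,a_i^4\mu),$$
where $C$ depends only on the type. If there is only one ring, or if all the signs defined in the proof are $+$, one may take $\vr=\vr_i$.
\end{proposition}

\proof Choose a source within $\zeta R$ of each ring point, and delays in $[0,\zeta R]$ with the right parities. There are at least $(xR^4)^k(cR)^k$ choices, and each gives a labelled map. Consider one ring, drop the index $i$, and measure distances and labels in units of $aR$.

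A vertex on a geodesic from $s_{j-1}$ to $s_j$ lies in some $X_y$ with $y\in[2j-2,2j]$, and its label is at most $1+3\zeta$. By (\ref{temp}) and the separation of the rings, it is incident to no face other than $f_{j-1}$ and $f_j$. So this geodesic meets an edge $\gamma_j$ of the scheme which separates these two faces.

Let $b$ be a vertex of $\gamma_j$ with label at most $1+4\zeta$. Since $\ell(b)=d(b,s_j)+\tau_j=d(b,s_{j-1})+\tau_{j-1}$, we have $\ell(b)\geq1-2\zeta$. The triangle inequality then shows that, on the successor paths from $b$ to $s_j$ and to $s_{j-1}$, the vertex with label $\ell$ belongs to $X_{2j-s}$ and to $X_{2j-2+s}$ respectively, where $s=\min(1,\ell)$.

Draw a simple closed curve through the faces $f_j$ which crosses each $\gamma_j$ once. It can be drawn along these successor paths. By separation, one of the two discs that it bounds contains no source of another ring. We call it the {\it empty disc}. Empty discs of distinct rings are disjoint, and the part of the labelled map inside an empty disc is a tree. The {\it sign} of the ring is $+$ if the contour of this tree meets the $\gamma_j$ in increasing order. With a single ring both discs are empty, and we choose the one with sign $+$.

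Follow $\gamma_j$ from its inner end, ignore its outer endpoint, and let $b_j$ be the first vertex of minimal label. Cut the edge that follows $b_j$. We obtain a piece $\tt$, and we claim that it is good for $\vr$ or $\vr^*$, according to the sign. The condition on stubs holds by construction. The condition on distances holds because $\pi$ does not increase distances and maps a vertex with position $y$ into $X_y$. Finally, the apex of side $j$ has a nonnegative label $\ell$ and two positions $2j\pm\min(1,\ell)$, so (\ref{temp}) gives $\ell<\eta$.

It remains to count the labelled maps so obtained. There are finitely many schemes. Piece $i$ has $O(R^{p_i})$ possible vectors of stub labels, so it contributes $O(R^{3p_i-5})$ times the corresponding $w$. By (W), the outer part of each $\gamma_j$ contributes $O(1)$ and every other outer edge of the scheme contributes $O(R)$. Each outer vertex of the scheme has $O(\mu R)$ possible labels.

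Replacing each inner tree by a trivalent one shows that these outer edges and vertices number at most $5k-10-\sum(3p_i-5)$. The total weight is thus at most $C\mu^CR^{5k-10}\prod w$. Divide by the number of choices of sources and delays. \cq

\begin{corollary}\label{cutcor}
{\rm(i)} For a type of value $v$,
$$\limsup_{\mu\to\infty}\mu^{-1/2}\log\limsup_{R\to\infty}Z_R(\mu,\{\hbox{there is a system of this type}\})\leq-2v.$$

{\rm(ii)} If $\vr$ is a cup, then $\liminf_rw_r(\vr,\eta,\mu)>0$ for all $\eta$ and all $\mu\geq10p$.
\end{corollary}

\proof For (i), use Lemma \ref{tame}(ii), take $x=e^{-\theta\sqrt\mu}$, and let $\theta\to0$. For (ii), note that the equator of a round sphere of circumference $2p$ carries a $(\vr,\eta,\zeta)$-ring when $\zeta$ is small. Then apply (B3), (\ref{port}) and Proposition \ref{cut} with a small fixed $x$. \cq

\subsection{Gluing}

Let $H$ be a connected planar map whose faces have degree at least $3$. Give each edge length $2$, and let $d_H$ be the path metric on the union of the edges. Each face $f$ is assigned a template $\vr_f$ along its contour and an accuracy $\eta_f\leq\eta_0$, where $\eta_0$ is a small absolute constant. Let $\eta_e$ be the largest accuracy of a face incident to an endpoint of the edge $e$. Finally, let $D_0$ be a pseudo-metric on the union of the edges such that $D_0\leq\vr_f$ along each face.

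\begin{proposition}\label{glue}
For $\mu\geq2$ and $r$ large, there is a set ${\cal G}$ of quadrangulations such that
\begin{equation}\label{gluecount}
Z_r(\mu-1,{\cal G})\geq\prod_fw_r(\vr_f,\eta_f,\mu)\prod_e\eta_e\,e^{-C\mu^{1/4}}.
\end{equation}
Each $q\in{\cal G}$ has vertices $s_x$, indexed by the vertices of $H$, with the following properties.

{\rm(a)} Every vertex of $q$ is within $(\mu+1)r$ of some $s_x$, and $d_q(s_x,s_y)\leq r\,d_H(x,y)$.

{\rm(b)} For all $x,y$, there are points $x=y_0,\ldots,y_M=y$ lying on edges $e_0,\ldots,e_M$, where each edge occurs at most $C$ times, such that
$$\frac1r\,d_q(s_x,s_y)\geq\sum_{i=1}^MD_0(y_{i-1},y_i)-C\sum_{i=0}^M\eta_{e_i}.$$
The constants $C$ are absolute.
\end{proposition}

\proof In each face, place one of the pieces counted by $w_r$, with the maximizing stub labels and with its stubs pointing to the edges of the face. For each edge $e$, choose an integer $h_e\in[(1-3\eta_e)r,(1-2\eta_e)r]$. Prolong both stubs pointing to $e$ by labelled paths stopped when they first hit $h_e$, identify the two ends, and graft a tree in each new corner. The new vertices form a piece with two stubs, the {\it connector} of $e$. We keep only connectors whose labels are within $C\eta_er$ of $r$. The result is a labelled map whose faces correspond to the vertices $x$ of $H$. Let $s_x$ be its sources, and let ${\cal G}$ be the set of all quadrangulations so obtained.

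\smallskip\noindent{\it Counting.} Put $u=\min(\eta_e,\mu^{-1/4})$, and split each descent into $O(\mu^{1/4})$ stages of at most $ur$ levels. By subsection 2.2, with probability at least $1/2$ a stage and its trees have $O((ur)^4)$ edges and a label range $O(ur)$. So the connectors of $e$ have total weight at least $\eta_er\,e^{-C\mu^{1/4}}$. If $H$ has $\nu$ vertices, Euler's formula shows that the constructions have total weight at least $r^{5\nu-10}$ times the right-hand side of (\ref{gluecount}).

Number the faces in all $\nu!$ ways. A given labelled map then arises at most $C^\nu$ times. Indeed, it suffices to specify which edges of its scheme contain connectors, and an isomorphism with $H$. The stubs are then recovered as the first passages of the legs at known labels.

A given $q$ corresponds to at most $(|q|+2)^\nu(3r)^\nu/|{\rm Aut}\,q|$ labelled maps with delays in $[-r,r]$. Since $(|q|+2)^\nu/\nu!\leq r^{4\nu}e^{(|q|+2)/r^4}$, we obtain (\ref{gluecount}).

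\smallskip\noindent{\it Distances.} If $x$ is an endpoint of $e$, its delay lies in $[-\eta_er,\eta_er]$. The vertex of label $h_e$ at which the two paths were joined is therefore within distance $r$ of the sources at both ends of $e$. Together with the bound on the labels, this gives (a).

For (b), we attach at most nine {\it walls} to each edge $e$. These are the seams issued from the corners adjacent to the stubs pointing to $e$ or to the stubs of its connector, and the image under $\pi$ of the graph of that connector. On a seam leading to $s_x$, a vertex with label $\ell$ is placed on $e$ at distance $\min(1,\ell^+/r)$ from $x$. The vertices of the last wall are placed at the midpoint of $e$. For two vertices of the same wall, $d_q/r$ is at least the $D_0$-distance between their places, because $\ell$ is $1$-Lipschitz.

We claim that the places given to one vertex $v$ by a wall of $e$ and by a wall of $e'$ are within $C(\eta_e+\eta_{e'})$ for $D_0$. A seam of $e$ runs through the connector of $e$ and the adjacent sides until its label falls below $\eta_er+1$. From then on its vertices are placed near $x$. So if $v$ belongs to a connector, all its places are near the midpoint of the same edge. If $v$ belongs to the piece of a face, Lemma \ref{lift} shows that each of its places is close to one of its positions in this piece, and two such positions are close because the piece is good. The case where $v$ is a source is clear. This proves the claim.

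Now follow a geodesic from $s_x$ to $s_y$. If some wall containing the current vertex is visited later, jump to the last visit to any such wall. Otherwise move on to the next vertex that lies on a wall. By Lemma \ref{lift}, a move of the second kind lifts to a path between boundary vertices of a good piece. Its length divided by $r$ is thus at least the $D_0$-distance between their positions, minus $\eta_f$. Record the places of the two ends of each move. A wall is never met again after it has been used, so it contributes a bounded number of records. The claim now gives (b). \cq

\section{The area of a normed plane}

For a norm $N$, let $J_0(N)$ be the infimum of $c(\vr)/|\vr|$ over all parallelogram templates of $N$. For a seminorm $N$, put
$$J(N)=\inf\{J_0(N'):N'\hbox{ is a norm and }N'\geq N\}.$$
The first two properties of an area function are immediate.

\begin{lemma}\label{finite}
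$J(\ell^1)<\infty$.
\end{lemma}

\proof Let $P$ consist of two $\ell^1$ squares of side $2$ glued along their boundaries. We first show that, for an absolute constant $C$ and every neighborhood $\U$ of $P$,
\begin{equation}\label{crude}
\liminf_{\mu\to\infty}\mu^{-1/2}\log\Theta(\mu,\U)\geq-C.
\end{equation}
Draw an $M\times M$ grid on each square. Select the boundary and about $K$ evenly spaced lines in each direction, and call them {\it wires}. Let $H$ be this grid, in which every edge off the wires is subdivided in two. Assign a cup to each face. Its accuracy is $\eta$ within three cells of the wires, and a small absolute constant $\eta_1$ elsewhere. Apply Proposition \ref{glue} with $D_0=d_H$ and $\mu=100$.

Let $x,y$ lie on wires, and join the points $y_i$ of (b) by shortest paths in $H$. Let $L_1$ and $L_2$ be the lengths of the resulting walk on and off the wires. The walk meets $O(1+L_1+L_2)$ edges, of which $O(L_2)$ have $\eta_e=\eta_1$. If $\eta_1$ is small enough, it follows that
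$$d_q(s_x,s_y)/r\geq(1-C\eta)(L_1+L_2/2)-C\eta\geq(1-C\eta)M\,d_P(x,y)-C\eta.$$
By (a), $q/(rM)$ is then within $C(\eta+1/K+1/M)$ of $P$. By Corollary \ref{cutcor}(ii), the right-hand side of (\ref{gluecount}) is at least $\exp(-CM^2-C(\eta)KM)$. We have $Z_{rM}(99M^4,{\cal G})\geq Z_r(99,{\cal G})$, so (\ref{port}) gives (\ref{crude}).

For every $\eta$, the four corners of $P$ form a ring for the $\ell^1$ template $\vr$ with $m=1$. Proposition \ref{cut} for a single ring, Lemma \ref{tame}(ii) and (\ref{crude}) give $c(\vr,\eta)\leq C$. \cq

\begin{lemma}\label{pave}
Let $S$ be an oriented normed sphere. For each triangle $\Delta$, let $\vr_\Delta$ be a positively oriented parallelogram template of a norm $N'_\Delta\geq N_\Delta$. For every neighborhood $\U$ of $S$,
$$\liminf_{\mu\to\infty}\mu^{-1/2}\log\Theta(\mu,\U)\geq-2\sum_\Delta|\Delta|\,\frac{\bar c(\vr_\Delta)}{|\vr_\Delta|}.$$
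If all the $\vr_\Delta$ coincide, $\bar c$ may be replaced by $c$.
\end{lemma}

\proof Fix $\delta>0$. Cut the triangles into convex polygons of diameter at most $\delta$, and let $F$ be the set of their corners. Add finitely many chords of the triangles, so that distances between points of $F$ along the drawn segments exceed $d_S$ by at most $\delta$. Call all these segments {\it wires}. They cut $S$ into convex polygons.

Let $t$ be small. Divide each wire segment of length $l$ into $\lceil l/2t\rceil$ equal edges. In each polygon contained in $\Delta$, draw in generic position the grid generated by $2mte_1$ and $2mte_2$, where $m,e_1,e_2$ are those of $\vr_\Delta$. Slide the ends of the grid lines along the wires to subdivision points, preserving their order. Divide each complete grid edge into $m$ edges and each truncated one into $m+2$ edges.

This defines a planar map $H$ and a $t$-Lipschitz map from its edges to $S$. Let $D_0$ be the pullback of $d_S/t$. Complete cells receive the template $\vr_\Delta$. The other faces receive cups; there are $O(1/t)$ of them and their degrees are bounded. Each $D_0$-ball of radius $1$ meets at most $L$ edges, where $L$ does not depend on $t$.

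Apply Proposition \ref{glue} with a common accuracy $\eta$ and a parameter $\mu_0$. In (b) we have $M+1\leq CL(1+\sum D_0(y_{i-1},y_i))$, whence
$$d_q(s_x,s_y)/r\geq(1-CL\eta)D_0(x,y)-CL\eta.$$
Every vertex of $H$ is within $d_H$-distance $C'\delta/t$ of $F$, where $C'$ depends only on the norms. By (a), if $\delta$, then $\eta$, then $t$ are small, $q/R$ lies in a closed subset of $\U$, where $R=r/t$.

There are at most $|\Delta|/(t^2|\vr_\Delta|)$ complete cells in $\Delta$. If $\theta>0$ and $\mu_0$ is large, each of them costs at most $2(\bar c(\vr_\Delta)+\theta)\sqrt{\mu_0}$ in the exponent of (\ref{gluecount}), its edges included, for all large $r$. The cups cost $O(1/t)$ in total. Use (\ref{port}) with $\mu=(\mu_0-1)t^{-4}$, and let $t\to0$, then $\mu_0\to\infty$.

With a single template, choose $\mu_0$ and $r$ along sequences that realize the lower limits defining $c(\vr,\eta)$. \cq

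\begin{lemma}\label{boot}
For every norm $N$, every $\theta>0$ and either orientation of the plane, $N$ has a parallelogram template $\vr'$ of that orientation with $\bar c(\vr')/|\vr'|\leq J_0(N)+\theta$.
\end{lemma}

\proof Choose $\vr$ with $c(\vr)/|\vr|$ close to $J_0(N)$. Let $S$ be the quotient of the torus $(\R^2/\Z^2,N)$ by $x\mapsto-x$. This is a normed sphere. By Lemma \ref{pave}, every neighborhood $\U$ of $S$ satisfies
\begin{equation}\label{pillow}
\liminf_{\mu\to\infty}\mu^{-1/2}\log\Theta(\mu,\U)\geq-2|S|\,c(\vr)/|\vr|.
\end{equation}

Let $\vr'$ have the required orientation and a large value of $m$. Place in $S$ a number $n\geq2$ of small copies of its parallelogram, at a common scale $a$, away from the four singular points and at mutual distances at least $40a$. We can arrange that $na^2|\vr'|$ is as close to $|S|$ as we wish. Since $e_1$ and $e_2$ are extreme points, a geodesic in one of these directions is a straight segment. So, for every $\eta$, these parallelograms carry a system of rings if $\zeta$ is small. This system persists in a neighborhood $\U$ of $S$.

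We check that all signs agree when $q/R\in\U$ and $\U$ is small. Extend a near-isometry from the vertices of $q$ to a continuous map $\Phi$ from the sphere to $S$, under which each face has a small image. Let $D_i$ be the empty disc of ring $i$. Then $\Phi(\partial D_i)$ follows the boundary of the $i$-th parallelogram and winds once around its center $y_i$.

Points mapped far from this parallelogram can be joined to the other sources without crossing $\partial D_i$, so they lie outside $D_i$. Hence the degree of $\Phi|_{D_i}$ at $y_i$ is the sign of the ring. Points mapped near $y_i$ can be joined to one another without crossing $\partial D_i$, so they all lie in $D_i$. Thus every sign equals the degree of $\Phi$, whatever the sources and delays.

Reflecting $q$ changes this degree and preserves the weight. So the maps with all signs $+$ carry at least half of the weight. Proposition \ref{cut}, Lemma \ref{tame}(ii) and (\ref{pillow}) now give $na^2\,\bar c(\vr',\eta)\leq|S|\,c(\vr)/|\vr|$ for every $\eta$. \cq

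\begin{proposition}\label{lower}
$J$ is a continuous area function. For every normed sphere $S$ and every neighborhood $\U$ of $S$,
$$\liminf_{\mu\to\infty}\mu^{-1/2}\log\Theta(\mu,\U)\geq-2\,\Area(S).$$
\end{proposition}

\proof The inequality follows from Lemmas \ref{pave} and \ref{boot}. Apply it to the doubled square $P$. By (B1) and Lemma \ref{rect}, a rescaled Brownian map close to $P$ satisfies ${\cal N}(t)\geq ct^{-2}$ for all $t$. By Lemma \ref{tame}(i), the left-hand side is then negative for small $\U$. So $J(\ell^1)>0$.

In an adapted basis, every norm lies between $\frac12\ell^1$ and $\ell^1$. With Lemma \ref{finite}, this gives the third property of an area function. Continuity follows from monotonicity, homogeneity and this property. \cq

\section{The main estimate}

The next proposition is deterministic. It says that a quadrangulation close to the target contains rings accounting for almost all of $\A(Y)$.

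\begin{proposition}\label{key}
Let $Y$ be a target of positive diameter and let $0<b<\A(Y)$. Suppose that $X_n=q_n/R_n\in\U_{1/n}(Y)$, and that $X_n$ is covered by $Kt_n^{-2}$ balls of radius $t_n$, where $t_n\to0$ and $t_nR_n\geq1$. Then there is a type of value greater than $b$, with parallelogram templates and rational $\eta_i,\zeta_i,a_i$, such that infinitely many $X_n$ contain a system of this type. This remains true with each $\eta_i$ replaced by $\eta_i/2$ in the definition of the rings.
\end{proposition}

We need two facts about Sobolev maps on a disc with values in complete metric spaces.
\begin{description}
\item{(S1)} Suppose that maps $u_n$, with possibly different target spaces, have bounded energies and stay at bounded $L^2$-distance from base points. Along a subsequence, the targets embed isometrically in one complete space, in which $u_n$ converges in $L^2$ to a map $u\in W^{1,2}$ \cite[Theorem 3.1]{GW}.
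\item{(S2)} If $u\in W^{1,2}$, then for a.e.\ $z$ there is a seminorm $N_z$ such that $d(u(y),u(y'))=N_z(y-y')+o(|y-y'|)$ as $y,y'\to z$ within a set of density one at $z$. The norm of $N_z$ is square integrable \cite[Section 4]{LW}.
\end{description}

\proof Fix a small $\theta>0$. We pass to subsequences without comment.

\smallskip\noindent{\it Step 1: two subgraphs.} If $Y$ is a matrix, let $F_n$ consist of $k$ points of $X_n$ that nearly realize it, and let $G_n$ be a union of geodesics between all pairs of them.

If $Y$ is a space, fix a small $\delta>0$. Let $F_n$ be a $\delta$-net of $X_n$ whose cardinality $k$ does not depend on $n$. Let $G_n$ be the graph of Lemma \ref{tiling} for $F_n$, together with geodesics between all pairs of points of $F_n$. Splitting a face by a geodesic chord does not increase perimeters, so the faces of $G_n$ have perimeter at most $12\delta$.

In both cases $G_n$ is connected and is a union of a bounded number of geodesics of bounded length. Let $\Gamma_n$ be the union of $G_n$ and the graph of Lemma \ref{tiling} for a $t_n$-net containing $F_n$. A face of the latter graph has diameter $O(t_n)$, so a geodesic has length $O(t_n)$ inside it. Hence the faces of $\Gamma_n$ have perimeter $O(t_n)$. Since $\Gamma_n$ has total length $O(1/t_n)$, the sum of the squares of these perimeters is bounded.

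The perimeters of the faces of $G_n$ have a bounded sum. We may thus select a fixed number of {\it large} faces, whose perimeters converge to positive limits, so that the squares of the remaining perimeters have a sum at most $\theta$.

\smallskip\noindent{\it Step 2: coordinates.} Consider a large face of $G_n$. Replace each face of $\Gamma_n$ inside it by a regular Euclidean polygon with the same perimeter, having one side per half-edge of its contour. Attach a half-infinite flat cylinder to the boundary of the resulting disc.

Embed $X_n$ in $\ell^\infty$ by its distance functions, and extend this embedding linearly to the edges. Extend it further to each polygon, with a bounded Lipschitz constant, and to the cylinder, as a constant along each ray. We obtain a map $u_n$ from a polyhedral plane to $\ell^\infty$.

Identify this plane conformally with $\C$, in such a way that the cylinder is the image of $\{|w|\geq1\}$ under a univalent map $g_n(w)=w+O(1/w)$. Such maps form a compact family, and the polygons lie in $\{|z|\leq2\}$. So we may assume that $g_n\to g$.

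By conformal invariance and Step 1, the energy of $u_n$ on $\{|z|<10\}$ is bounded. The $L^2$ bound follows, because the cylinder is mapped into $G_n$. Let $u$ and $N_z$ be given by (S1) and (S2). Let $I$ be the sum of the integrals $\int J(N_z)\,dz$ over the large faces.

\smallskip\noindent{\it Step 3: $I>b$ if $\delta$ and $\theta$ are small.} Equip $\R^k$ with the sup norm. For a Lipschitz loop $\gamma$ in $\R^k$, let ${\rm Fill}(\gamma)$ be the infimum of $\int J(\|dU\cdot\|)$ over Lipschitz discs $U$ with boundary $\gamma$. Coning gives ${\rm Fill}(\gamma)\leq C\,{\rm length}(\gamma)^2$. Linear interpolation shows that Fill is continuous under uniform convergence of loops with bounded Lipschitz constants. Since $J$ is continuous and has quadratic growth, the integral is continuous for strong convergence in $W^{1,2}$.

Let $U_n$ consist of the $k$ coordinates of $u_n$ given by the distances to $F_n$, and let $\gamma_n$ be the corresponding boundary loop of a large face. We may assume that $\gamma_n\to\gamma$ uniformly and that $U_n\to U$ in $L^2$. Then $U\in W^{1,2}$ and $\|dU_z\cdot\|\leq N_z$ a.e. Moreover $U(g(w))=\gamma(w/|w|)$ for $|w|>1$. Smoothing $U$ inside the curve $g(\{|w|=4\})$ gives
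$$\lim_n{\rm Fill}(\gamma_n)={\rm Fill}(\gamma)\leq\int J(N_z)\,dz.$$

Fix a large $n$. Fill the large faces of $G_n$ by almost optimal piecewise linear discs, and the other faces by cones. Append to this map a very small multiple of a piecewise linear embedding of the sphere in $\R^3$, and pull back the sup norm. This gives a normed sphere $S$ with $\Area(S)\leq I+C\theta$.

Distances in $S$ between points of $F_n$ are at least those in $X_n$, because of the $k$ coordinates. They are larger by at most $\theta$, because $G_n$ contains geodesics between these points. If $Y$ is a matrix, the definition of $\A(Y)$ gives $I>b$.

If $Y$ is a space, we also need $F_n$ to be dense in $S$. We may assume that each face of $G_n$ is filled with area $A\leq C\delta^2$, since otherwise a cone is better. Approximate the distance to the boundary of this disc by a piecewise linear function. By the coarea inequality, some level set, at a height between $\sqrt\delta/2$ and $\sqrt\delta$, is a union of disjoint polygonal loops of total length at most $CA/\sqrt\delta$.

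Replace the interiors of the outermost loops by cones. This adds an area at most $CA^2/\delta\leq C\delta A$. Every point is now within $C\sqrt\delta$ of $G_n$, and hence of $F_n$. The modified sphere is within $C\sqrt\delta+C\theta$ of $Y$ and has area at most $(1+C\delta)(I+C\theta)$. Again $I>b$.

\smallskip\noindent{\it Step 4: a ring near almost every point.} Work in one large face. To each $y\in\C$ we associate a vertex $v(y)$ of $\Gamma_n$ within $O(t_n)$ of $u_n(y)$, chosen on the boundary of its polygon or near the foot of its ray. Every vertex of $q_n$ is within $t_n$ of $\Gamma_n$. So a path of $q_n$ issued from $v(y)$ has a {\it shadow}, namely a path of $\C$ issued from $y$ along which $u_n$ follows the given path up to $O(t_n)$. If the path reaches $G_n$, we let its shadow escape to infinity along a ray.

We may assume that the energy measures of $u_n$ converge weakly. Let $z$ be a point where (S2) holds, $N=N_z$ is a norm, and the limiting energy measure has finite upper density. Fix an adapted basis, an integer $m$, and an accuracy $\eta$. Let $\vr$ be the corresponding template. For $a>0$, let
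$$B=z+a\,[-20,2m+20]^2,$$
where coordinates are taken in this basis.

Fix a small $h$ with $1/h$ an integer. Let $\Lambda$ be the grid of mesh $ha$ on $z+a[-19,2m+19]^2$, translated by a vector of $[0,ha]^2$. We claim that, if $a$ is small and then $n$ is large, the translation can be chosen so that
\begin{equation}\label{grid}
\big|\,\|u_n(y)-u_n(y')\|-N(y-y')\big|\leq ha\qquad\hbox{for all }y,y'\in\Lambda.
\end{equation}
Indeed, by Fubini's theorem, for half of the translations the energy of $u_n$ along $\Lambda$ is at most $C'a$, where $C'$ depends on $z,m,h$ only. Then $u_n$ varies by at most $C''(a|y-y'|)^{1/2}$ along each line. It therefore suffices to check (\ref{grid}), with $ha/2$ on the right, at a bounded number of points. For these points, (S2) and the convergence of $u_n$ in measure show that the proportion of bad translations is small.

Let $y_j$ be the $4m$ points with spacing $2a$ on the boundary of the translated parallelogram $z+a[0,2m]^2$, and put $z_j=v(y_j)$. A path from some $z_j$ to $G_n$, or to a vertex $v(y)$ with $y\notin B$, has a shadow that crosses the outer boundary of $\Lambda$. By (\ref{grid}), it has length greater than $15a$. These vertices and those of the other faces of $G_n$ form a set which is connected by steps of size $O(t_n)$. This will give the separation property.

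We now verify that $(z_j)$ is a $(\vr,\eta/2,\zeta)$-ring at scale $a$, if $\zeta$ is small and $h\leq\zeta/10$. The first condition follows from (\ref{grid}). Let $v\in X_y$ with $y=2j+s$. Then $v$ lies on a path from $z_j$ to $z_{j+1}$ of length at most $(2+20\zeta)a$, whose shadow stays inside the outer boundary of $\Lambda$.

The last visit of the shadow to $\Lambda$ before $v$ and its first visit after $v$ lie on the same cell. Since the path is within $21\zeta a$ of being shortest, the portion between these visits has length $O(\zeta a)$. So $v$ is within $O(\zeta a)$ of $u_n(y')$ for some $y'\in\Lambda$, and
$$N(y'-y_j)\leq(s+O(\zeta))a,\qquad N(y_{j+1}-y')\leq(2-s+O(\zeta))a.$$
The direction of $y_{j+1}-y_j$ is an extreme point of the unit ball. For small $\zeta$, this forces $y'$ to be within $\eta a/8$ of the point of the segment $[y_j,y_{j+1}]$ at distance $sa$ from $y_j$. The second condition now follows from (\ref{grid}).

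\smallskip\noindent{\it Step 5: covering.} Take $m$ so large that $(2m)^2\geq(1-\theta)(2m+40)^2$. For each $z$ as in Step 4, choose a rational $\eta$ such that both $c(\vr,\eta)$ and $c(\vr^*,\eta)$ are at least $(1-\theta)J(N_z)|\vr|$. Suppose also that $z$ is a Lebesgue point of $J(N_\cdot)$. For all small rational $a$, the ring in $B$ then has value at least
$$(1-3\theta)\int_BJ(N_y)\,dy.$$
Note that $J(N_z)=0$ when $N_z$ is degenerate. By Vitali's covering theorem, applied in each large face, finitely many disjoint boxes $B$ have total value at least $(1-4\theta)I$. For $n$ large, their rings form a system, by the separation obtained in Step 4. To conclude, apply Step 3 with a number between $b$ and $\A(Y)$ in place of $b$. \cq

\section{The main results}

Targets of diameter zero are trivial, and we exclude them. We first determine the asymptotics of $\Theta$.

\begin{proposition}\label{laplace}
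For all small $\delta$, $\liminf_\mu\mu^{-1/2}\log\Theta(\mu,\U_\delta(Y))\geq-2\A(Y)$. If $b<\A(Y)$, then $\limsup_\mu\mu^{-1/2}\log\Theta(\mu,\U_\delta(Y))\leq-2b$ for some $\delta>0$.
\end{proposition}

\proof The first assertion follows from Proposition \ref{lower}, since $\U_\delta(Y)$ is open.

For the second one, we may assume that $b>0$, and we fix $b'\in\,]b,\A(Y)[$. For each choice of the number of rings, of the integers $m_i$ and of the rationals $\eta_i,\zeta_i,a_i$, consider the tuples of templates giving a value greater than $b'$. Select a countable subset of them which is dense for the uniform norm. Enumerate all the types so obtained as ${\bf R}_1,{\bf R}_2,\ldots$ A system with halved accuracies, as in Proposition \ref{key} applied with $b'$, is a system of one of these types.

Suppose that the assertion fails. For each $n$, there are then arbitrarily large $\mu$ such that $\Theta(\mu,\U_{1/n}(Y))\geq e^{-2b\sqrt\mu}$. Fix $K$ large. By Corollary \ref{cutcor}(i) and Lemma \ref{tame}(i), for large $\mu$ and then large $R$, a smaller weight is carried by those maps in $\U_{1/n}(Y)$ which contain a system of one of the types ${\bf R}_1,\ldots,{\bf R}_n$, or for which ${\cal N}(2\mu^{-1/4})>K\sqrt\mu$.

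By (\ref{port}), we can choose $\mu_n\geq n$, $R_n\geq\mu_n$ and $q_n/R_n\in\U_{1/n}(Y)$ with neither property. This contradicts Proposition \ref{key} with $t_n=2\mu_n^{-1/4}$. \cq

\noindent{\bf Proof of Proposition \ref{rate}:} (i) Clearly $\A(S)\leq\Area(S)$. As in the proof of Lemma \ref{boot}, small parallelograms with large $m$ in the triangles of $S$ form a system whose value exceeds $\Area(S)-\theta$. This system persists near $S$. Corollary \ref{cutcor}(i), (\ref{port}) and the first assertion of Proposition \ref{laplace} give $\A(S)\geq\Area(S)-\theta$.

(ii) Let $a_1,a_2$ be the sides of the rectangle in Lemma \ref{rect}. On a normed sphere, the map $\Psi$ of that lemma has degree zero. So almost every point of the rectangle has at least two preimages. Since $J(N_\Delta)\geq|\det d\Psi|\,J(\ell^1)$, the area formula gives $\A(d)\geq2J(\ell^1)a_1a_2$. Equality is obtained from two $\ell^1$ rectangles glued along their boundaries, with thin tubes of suitable lengths attached at the corners.

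(iii) A finite tree is approximated by thin polyhedral spheres of arbitrarily small area. Conversely, if $\A(Y)=0$, then by (ii) all quadruples satisfy $\Sigma_1=\Sigma_2$. This characterizes tree metrics, and real trees among geodesic spaces.

If $k$ vertices of a planar graph nearly realize $d$, keep only geodesics between them and fill the faces by cones, as in Step 3 above. The resulting area is at most $C(k^2\max d_{ij})^2$. In the other direction, polygonal paths drawn on a normed sphere form a planar graph. \cq

\noindent{\bf Proof of Theorems \ref{main1} and \ref{main2}:} Put $P_\delta(\ve)=P(\ve\mm\in\U_\delta(Y))$. If $\beta$ is small in terms of $\delta$ and $Y$, multiplying the volume by a factor between $(1-\beta)$ and $(1-\beta)^{-1}$ maps $\U_\delta(Y)$ into $\U_{2\delta}(Y)$. Hence
$$\Theta(\mu,\U_{2\delta}(Y))\geq c\beta\,\ve^{-10}e^{-\mu(1+\beta)\ve^4}P_\delta(\ve).$$
Take $\mu=b^2\ve^{-8}$ with $0<b<\A(Y)$. Proposition \ref{laplace} gives
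$$\lim_{\delta\to0}\limsup_{\ve\to0}\ve^4\log P_\delta(\ve)\leq-\A(Y)^2.$$

For the lower bound, first let $Y=S$ be a normed sphere, and put $A=\Area(S)=\A(S)\in\,]0,\infty[$. Fix $\delta$ and $\beta$ as above, and set $\mu=A^2\ve^{-8}$. Choose $\delta'<\delta$ such that the upper bound of Proposition \ref{laplace} holds with $b=A-\theta$.

Compare with the parameters $\mu(1\pm\beta)^{-2}$. The contributions of the volumes $V\geq(1+\beta)\ve^4$ and $V\leq(1-\beta)\ve^4$ to $\Theta(\mu,\U_{\delta'}(S))$ are at most
$$\exp\Big(-\ve^{-4}\Big[A^2\Big((1\pm\beta)+\frac1{1\pm\beta}\Big)-O(\theta)\Big]\Big).$$
For small $\theta$, this is negligible in comparison with the lower bound $\exp(-(2A^2+o(1))\ve^{-4})$ on the whole integral. The remaining volumes contribute at most $C\ve^{-10}e^{-\mu(1-\beta)\ve^4}P_{2\delta}(\ve)$. Letting $\beta\to0$, we obtain $\liminf\ve^4\log P_{2\delta}(\ve)\geq-A^2$.

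For a general target, $\U_\delta(Y)$ is a neighborhood of each normed sphere that it contains. So $\liminf\ve^4\log P_\delta(\ve)\geq-\A(Y)^2$. This proves Theorem \ref{main1} and the upper bound in Theorem \ref{main2}.

Finally, by (B1), all balls of radius $\delta$ in $\ve\mm$ have $\lambda$-measure at least $e^{-\theta/\ve^4}$, outside an event of probability $O(e^{-p\theta/\ve^4})$ for every $p$. When this holds and $\ve\mm\in\U_\delta(d)$, the distances between $x_1,\ldots,x_k$ are within $3\delta$ of $d$ with conditional probability at least $e^{-k\theta/\ve^4}$. Letting $\theta\to0$ completes the proof of Theorem \ref{main2}. \cq

\section{Asymptotics for large planar maps}

\noindent{\bf Proof of Proposition \ref{discrete}:} The Gromov--Hausdorff--Prokhorov convergence implies that $(n^{-1/4}d_{gr}(v_i,v_j))_{i,j\leq k}$ converges in distribution to $(D(x_i,x_j))_{i,j\leq k}$. So the lower and upper limits in $n$ of the probability in the statement lie between the corresponding probabilities for $\mm$ with parameters $\delta$ and $2\delta$. Theorem \ref{main2} and Proposition \ref{rate}(ii) give the result, with $\kappa=J(\ell^1)^2/4$. \cq

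The same argument gives the rate $\A(d)^2$ for any number of vertices, and the rate $\A(X)^2$ for Gromov--Hausdorff balls. After normalizing distances, it applies with the same $J$ to every family of planar maps that converges to the Brownian map in the relevant topology.

\end{document}
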